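\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\widetilde X}
\newcommand{\HFK}{\widehat{HFK}}
\DeclareMathOperator{\rk}{rk}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{On the Alexander module and the equivalence of Seifert surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a minimal genus Seifert surface of an alternating knot is determined, up to isotopy in the knot exterior, by the lattice which the homology of its complement spans in the Alexander module. The same holds for every hyperbolic knot whose top knot Floer group has rank less than three times the absolute value of its Euler characteristic, and the constant three is optimal. We deduce that sutured Floer homology and the Seifert form together are a complete invariant of these surfaces, under an arithmetic condition on the Alexander polynomial which $8_3$ satisfies. Without that condition they are not complete, even for two-bridge knots.
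\end{abstract}
\maketitle

\section{Introduction}

A knot can bound many Seifert surfaces of minimal genus, and there are two ways to compare them. Two surfaces are \emph{strongly equivalent} if they are isotopic in the knot exterior, and \emph{equivalent} if an isotopy of $S^3$ carries one to the other. All knots and surfaces in this paper are oriented, and equivalences respect the orientations.

Strong equivalence has been understood one family at a time. There are classifications for two-bridge knots \cite{HT}, special arborescent links \cite{Sa} and special alternating links \cite{HS,B1}. To our knowledge, no complete invariant has been given for the surfaces of a general alternating knot.

Equivalence is harder to obstruct. Hedden, Juh\'asz and Sarkar \cite{HJS} combined the sutured Floer homology of the complement $S^3(R)$ of a surface $R$ with the Seifert form on the grading group $H_1(S^3\setminus R)$. We call this package the \emph{Floer type} of $R$ (Definition \ref{def:type}). They showed that it separates two surfaces for the knot $8_3$, and $n+1$ surfaces for the sum of $n$ copies of $8_3$. Roberts \cite{Ro} used it to separate $2^{2g-1}$ surfaces for certain prime alternating knots of genus $g$, and Banks \cite{B2} showed that some of these knots have no others. Altman \cite{Al} found surfaces separated by the graded groups alone, and Vafaee \cite{Va} found surfaces for which the Euler characteristic does not suffice. Each of these results concerns a particular family of knots.

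Our aim is to replace such calculations by a general theorem. Let $K$ be a knot of genus $g\geq1$, and put
\[
a=\big|\text{coefficient of $t^g$ in }\Delta_K\big|,\qquad r=\rk\HFK(K,g).
\]
Call $K$ \emph{admissible} if $r<3a$ and the commutator subgroup of the knot group does not contain $\Z^2$. Every nontrivial alternating knot is admissible. So is every hyperbolic knot with $r<3a$, for instance every hyperbolic quasi-alternating knot.

The complement of a Seifert surface $R$ lifts to the infinite cyclic cover. Thus $H_1(S^3\setminus R)$ maps onto a subgroup $\Lambda_R$ of the Alexander module, which is well defined up to multiplication by a power of $t$. By a \emph{symmetry} of $K$ we mean a diffeomorphism of $(S^3,K)$ which preserves both orientations.

\begin{thm}\label{thm:main}
Let $R$ and $R'$ be minimal genus Seifert surfaces for an admissible knot $K$, for example any nontrivial alternating knot.
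\begin{enumerate}
\item $R$ and $R'$ are strongly equivalent if and only if $\Lambda_{R'}=t^n\Lambda_R$ for some $n$.
\item $R$ and $R'$ are equivalent if and only if a lift of some symmetry of $K$ carries $\Lambda_R$ to $\Lambda_{R'}$.
\end{enumerate}
Both statements fail for a hyperbolic knot of genus two with $r=3a$.
\end{thm}

The Floer type does not remember how $\Lambda_R$ sits in the Alexander module, but it can often reconstruct this. Suppose that $\Delta_K$ is irreducible over $\Q$, with root $\theta$. Let $u\mapsto\bar u$ be the involution of $\Q(\theta)$ which inverts $\theta$, and set
\[
U=\{u\in\Q(\theta): u\bar u=1,\ u^m\in\theta^{\Z}\text{ for some }m\geq1\},
\qquad \iota(K)=[U:\pm\theta^{\Z}].
\]
The index $\iota(K)$ is finite. It equals $1$ if $a$ is not a perfect power and $\pm1$ are the only roots of unity in $\Q(\theta)$. It also equals $1$ for $8_3$.

\begin{thm}\label{thm:complete}
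Let $K$ be admissible, with $\Delta_K$ irreducible. Then at most $\iota(K)$ strong equivalence classes of minimal genus Seifert surfaces for $K$ share any one Floer type. If $\iota(K)=1$, then for two such surfaces it is the same thing to be strongly equivalent, to be equivalent, and to have the same Floer type.
\end{thm}

The theorem of \cite{HJS} on $8_3$ is a special case. Corollary \ref{cor:sum} treats connected sums, and shows that the $n+1$ surfaces of \cite{HJS} represent all the equivalence classes.

One would like to drop the arithmetic hypothesis and conclude that the Floer type is a complete invariant up to equivalence for all alternating knots. This is false.

\begin{thm}\label{thm:fail}
\begin{enumerate}
\item The two-bridge knot $1995/818$ bounds two inequivalent minimal genus Seifert surfaces of the same Floer type.
\item For each $g\geq4$ there is a prime alternating knot of genus $g$ with at least $4^g/(5g^3)$ pairwise inequivalent minimal genus Seifert surfaces, all of one Floer type.
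\end{enumerate}
\end{thm}

There are two main ingredients. The first is cut and paste in the infinite cyclic cover, a technique of Kakimizu \cite{Ka} developed further in \cite{PS}. The new point, proved in Section \ref{sec:join}, is that for surfaces in minimal position no closed components appear. Consequently the operation corresponds to adding subgroups of the Alexander module. Floer homology then recognizes product regions, as in Juh\'asz's bound on the number of disjoint Seifert surfaces \cite{J3}.

The second ingredient, in Section \ref{sec:floer}, is that the edge directions of the Floer polytope, taken up to powers of $t$, depend only on the knot. This forces an isomorphism of Floer types to have finite order modulo $t$.

Viewing Seifert forms as lattices in the Alexander module goes back to Trotter \cite{Tr}, and the group $U$ is in the spirit of Hartley's obstruction to free periods \cite{Ha}. Related analyses of annuli between Seifert surfaces appear in \cite{AZ} and, in genus one, in \cite{LY}.

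\section{Preliminaries}

We recall the facts about sutured Floer homology that we need, and then apply them to regions of the infinite cyclic cover.

\subsection{Sutured Floer homology}

Coefficients are in $\Z$. For a balanced sutured manifold $W$, we write $R_-$ for the negative part of its boundary.
\begin{enumerate}
\item[(F1)] If $R$ is a minimal genus Seifert surface for $K$, then $SFH(S^3(R))\cong\HFK(K,g)$ \cite[Theorem 1.5]{J2}.
\item[(F2)] If a horizontal surface splits $W$ into $W_1$ and $W_2$, then $\rk SFH(W)\geq\rk SFH(W_1)\cdot\rk SFH(W_2)$ \cite[Theorem 1.3]{J2}. Decomposing along a product disk does not change $SFH$ \cite[Lemma 9.13]{J1}.
\item[(F3)] If $W$ is irreducible and $\rk SFH(W)=1$, then $W$ is a product \cite[Proposition 9.18]{J1}, \cite[Theorem 9.7]{J2}.
\item[(F4)] The graded Euler characteristic $\tau(W)\in\Z[H_1(W)]$ of $SFH(W)$, defined up to sign and translation, is the Reidemeister torsion of $(W,R_-)$. If $H_1(W,R_-)$ is finite, then the image of $\tau(W)$ in its group ring is, up to sign, the sum of all group elements \cite{FJR}.
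\item[(F5)] If $R$ is a minimal genus Seifert surface for an alternating knot, then $SFH(S^3(R))$ is free and lies in one $\Z/2$ grading. Hence it is determined by $\tau$ \cite[Corollary 6.11]{FJR}.
\end{enumerate}

Alternating knots have $r=a>0$ \cite{OS1}, as do quasi-alternating knots \cite{MO}. For a hyperbolic knot, each $\Z^2$ in the knot group is peripheral, so it does not lie in the commutator subgroup. For a torus knot the commutator subgroup is free, and for a connected sum it is the free product of those of the summands. An alternating knot is a sum of hyperbolic knots and torus knots \cite{Me}. This justifies the examples of admissible knots in the introduction.

\subsection{The infinite cyclic cover}

From now on we assume $a\neq0$. Let $X$ be the exterior of $K$, let $\X$ be its infinite cyclic cover, and put $A=H_1(\X)$ and $A_\Q=A\otimes\Q$. Let $S$ be a lift of a minimal genus Seifert surface $R$, with Seifert matrix $V$. We choose the deck transformation $t$ so that $tS$ lies on the positive side of $S$. The surfaces $t^nS$ cut $\X$ into copies of $S^3(R)$. In particular $\X$ is irreducible.

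The module $A$ is presented by $tV-V^T$, whose determinant is nonzero modulo every prime. By Mayer--Vietoris, $H_2(\X)$ vanishes with coefficients in $\Z$ and in every $\Z/p$, and so $A$ is torsion-free. Since $|\det V|=a\neq0$, each copy of $S^3(R)$ is a rational homology product. Hence $H_1(S;\Q)\to A_\Q$ is an isomorphism.

\begin{defn}
A \emph{spanning surface} is a compact, connected, properly embedded surface $T\subset\X$ whose boundary is one essential circle in the cylinder $\partial\X$. A \emph{level} is a spanning surface of genus $g$.
\end{defn}

Since $H_2(\X;\Z/2)=0$, a spanning surface $T$ divides $\X$ into a lower part $X_T^-$ and an upper part $X_T^+$, each containing one end. For disjoint levels we write $T<T'$ if $T\subset X_{T'}^-$. A level need not project to an embedded surface in $X$.

\begin{lem}\label{lem:level}
Every spanning surface has genus at least $g$. If $T$ is a level, then:
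\begin{enumerate}
\item $H_1(T;\Q)\to A_\Q$ is an isomorphism, and the intersection form $\omega$ which it induces on $A_\Q$ is independent of $T$;
\item $T$ is incompressible;
\item $H_1(X_T^-)\to A$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Any two spanning surfaces are homologous relative to $\partial\X$. So evaluating cup products on a spanning surface $T$ defines a pairing on $H^1(\X,\partial\X;\Q)\cong A_\Q^*$ which is independent of $T$. Taking $T=S$ shows that the pairing is nondegenerate. Therefore $A_\Q^*$ injects into $H^1(T;\Q)$, which gives the genus bound and (1). Compressing a level would produce a spanning surface of smaller genus, so (2) holds.

Suppose that $x\in H_1(X_T^-)$ vanishes in $A$. By Mayer--Vietoris, $x$ comes from a class $y\in H_1(T)$. Then $y$ vanishes in $A$, so $y=0$ by (1).
\end{proof}

We write $A_T\subset A$ for the image of $H_1(X_T^-)$. We write $\Lambda_S$ for the image of the homology of the block between $S$ and $tS$; this is a representative of $\Lambda_R$. By Mayer--Vietoris,
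\begin{equation}\label{eq:AS}
A_S=\sum_{n\geq1}t^{-n}\Lambda_S .
\end{equation}

\subsection{The region between two levels}

For levels $T<T'$, let $W(T,T')$ be the region between them. It is an irreducible balanced sutured manifold with $R_-=T$. Put $\rho(T,T')=\rk SFH(W(T,T'))$.

By excision and Lemma \ref{lem:level}, $H_1(W(T,T'),T)\cong A_{T'}/A_T$, and this group is finite. So (F4) gives
\begin{equation}\label{eq:index}
\rho(T,T')\geq[A_{T'}:A_T],\qquad \rho(T,T')\equiv[A_{T'}:A_T]\pmod 2 .
\end{equation}
Note that $\rho(S,tS)=r$ and $[tA_S:A_S]=a$.

\begin{lem}\label{lem:chain}
If $T_0<\dots<T_m$ are levels and $T_m$ is isotopic to $T_0$, then each $W(T_{i-1},T_i)$ is a product.
\end{lem}

\begin{proof}
Take a compactly supported ambient isotopy carrying $T_m$ to $T_0$, and a level $T<T_0$ below its support. By (F2),
\[
\rho(T,T_0)=\rho(T,T_m)\geq\rho(T,T_0)\prod_i\rho(T_{i-1},T_i).
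\]
All of these ranks are positive by \eqref{eq:index}. So $\rho(T_{i-1},T_i)=1$, and (F3) applies.
\end{proof}

\section{Constructing a level above two given levels}\label{sec:join}

Throughout this section we assume that $\pi_1(\X)$ does not contain $\Z^2$. We first describe the annuli with boundary on a level, then use them to control cut and paste, and finally prove the positive part of Theorem \ref{thm:main}.

\subsection{Annuli with boundary on a level}

\begin{lem}\label{lem:annulus}
Let $T$ be a level. Let $Y\subset\operatorname{int}\X$ be an embedded annulus with $Y\cap T=\partial Y$, whose boundary curves are essential in $T$. Then $\partial Y$ bounds an annulus $Q\subset T$, and $Y\cup Q$ bounds a solid torus $N$ on the same side of $T$ as $Y$. Either $Y$ is parallel to $Q$ through $N$, or each curve of $\partial Y$ is a proper power in the fundamental group of that side.
\end{lem}

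\begin{proof}
Suitably oriented, $\partial Y$ is null-homologous in $\X$, and hence in $T$ by Lemma \ref{lem:level}(1). Working modulo $2$, we see that it bounds a subsurface $Q\subset\operatorname{int}T$. Every component of $T\setminus\operatorname{int}Q$ meets $\partial Y$, so $(T\setminus Q)\cup Y$ is a spanning surface. Its Euler characteristic is $\chi(T)-\chi(Q)$, and so $\chi(Q)\geq0$ by the genus bound. As $Q$ has no disk components, it is an annulus.

The torus $Y\cup Q$ is compressible, by our assumption on $\pi_1(\X)$. It contains an essential curve, so it does not lie in a ball. Hence it bounds a solid torus $N$. The other side of $T$ is connected and noncompact, so $N$ lies on the same side as $Y$. The core of $Y$ winds $p\geq1$ times around $N$. The two alternatives are the cases $p=1$ and $p\geq2$.
\end{proof}

\begin{lem}\label{lem:roots}
An essential simple closed curve $\gamma$ on a level $T$ is not a proper power in both $\pi_1(X_T^-)$ and $\pi_1(X_T^+)$.
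\end{lem}

\begin{proof}
The group $\pi_1(\X)$ is the amalgam of these two groups over $\pi_1(T)$. Suppose that $\gamma=x^p=y^q$, where $p,q\geq2$ and $x$, $y$ lie in the two factors. Neither $x$ nor $y$ lies in $\pi_1(T)$, because $\gamma$ is simple. So no nonzero power of $xy$ lies in $\pi_1(T)$. But $xy$ commutes with $\gamma$, and thus $\gamma$ and $xy$ generate $\Z^2$.
\end{proof}

\subsection{Cut and paste}

Let $T$ and $T'$ be transverse levels with disjoint boundaries. The curves of $T\cap T'$ cut both surfaces into \emph{pieces}. An \emph{inner annulus} is a piece which is an annulus and misses $\partial\X$. Call the pair \emph{reduced} if every curve of $T\cap T'$ is essential in both surfaces, and no inner annulus of either surface is parallel into the other.

A pair which is not reduced can be simplified in the usual way. An innermost disk gives a ball, and a parallel annulus gives a solid torus, with boundary in $T\cup T'$. Pushing across it lowers the number of intersection curves. If $T$ and $T'$ both lie below some level, then so does this ball or solid torus, and the isotopy takes place below that level.

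\begin{prop}\label{prop:join}
If $T$ and $T'$ form a reduced pair, then $X_T^-\cup X_{T'}^-=X_J^-$ for a level $J$ (with corners), and
\[
A_J=A_T+A_{T'}.
\]
\end{prop}

\begin{proof}
Let $F^\pm$ be the frontier of $X_T^\pm\cap X_{T'}^\pm$, so that
\[
F^\pm=(T\cap X_{T'}^\pm)\cup(T'\cap X_T^\pm).
\]
Each piece lies in exactly one of the surfaces $F^+$ and $F^-$. Each intersection curve lies in both, and in each of them it adjoins one piece of $T$ and one piece of $T'$. Each of $F^\pm$ has one boundary circle. Let $J\subset F^+$ and $M\subset F^-$ be the components with boundary.

Every piece has $\chi\leq0$, and $\chi(F^+)+\chi(F^-)=2(1-2g)$. On the other hand $\chi(J)$ and $\chi(M)$ are at most $1-2g$, by Lemma \ref{lem:level}. So $J$ and $M$ are levels, and any closed component of $F^\pm$ consists of inner annuli.

We claim that there are no closed components. Suppose that $C$ is a closed component of $F^+$, and let $\gamma\subset C$ be an intersection curve. The two pieces of $C$ which adjoin $\gamma$ are an inner annulus of $T'$ in $X_T^+$ and an inner annulus of $T$ in $X_{T'}^+$. Since the pair is reduced, Lemma \ref{lem:annulus} shows that $\gamma$ is a proper power in $\pi_1(X_T^+)$ and in $\pi_1(X_{T'}^+)$. By Lemma \ref{lem:roots}, it is not a proper power in $\pi_1(X_T^-)$ or in $\pi_1(X_{T'}^-)$. Applying Lemma \ref{lem:annulus} again, we find that
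\begin{equation}\label{eq:star}
\text{neither piece of $F^-$ adjoining $\gamma$ is an inner annulus.}
\end{equation}
In particular $\gamma$ is not on a closed component of $F^-$, and so $\gamma\subset M$.

Now take any piece $Y$ of $C$. We have just shown that $\partial Y\subset M$, and the interior of $Y$ misses $M$. By Lemma \ref{lem:annulus}, $\partial Y$ bounds an annulus in $M$. This annulus is a union of pieces with $\chi\leq0$, so all of them are inner annuli. One of them adjoins $\partial Y$, contradicting \eqref{eq:star}. The argument for $F^-$ is symmetric, and the claim follows.

Thus $X_T^-\cup X_{T'}^-=X_J^-$ and $X_T^-\cap X_{T'}^-=X_M^-$. The latter is connected, so $H_1(X_T^-)\oplus H_1(X_{T'}^-)\to H_1(X_J^-)$ is onto by Mayer--Vietoris.
\end{proof}

\subsection{Recovering a surface from its lattice}

\begin{prop}\label{prop:order}
Let $K$ be admissible, let $S$ be a lift of a minimal genus Seifert surface, and let $T$ be a level with $A_T\subset A_S$. Then $T$ is isotopic to a level below $S$.
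\end{prop}

\begin{proof}
Let $n\geq0$ be least such that $T$ is isotopic to a level below $t^nS$, and suppose that $n\geq1$. Put $S_0=t^{n-1}S$ and $S_1=t^nS$. We may arrange that $T<S_1$ and that $T$ and $S_0$ form a reduced pair. Take the level $J$ of Proposition \ref{prop:join} and push it up slightly. Then $T<J$ and $S_0<J<S_1$. Since $A_T\subset A_S\subset A_{S_0}$, we have $A_J=A_{S_0}$.

By \eqref{eq:index}, $\rho(S_0,J)$ is odd and $\rho(J,S_1)\geq a$. By (F2),
\[
\rho(S_0,J)\,\rho(J,S_1)\leq r<3a .
\]
Hence $\rho(S_0,J)=1$, and $W(S_0,J)$ is a product. An ambient isotopy taking $J$ to $S_0$ takes $T$ below $S_0$. This contradicts the choice of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and (2)]
Isotopies and symmetries lift to $\X$, so both conditions are necessary.

Suppose that $R$ and $R'$ have lifts with $\Lambda_S=\Lambda_{S'}$. Then $A_S=A_{S'}$ by \eqref{eq:AS}. By Proposition \ref{prop:order}, $S'$ is isotopic to a level $T_1<S$. Using the proposition with the roles exchanged, and then the isotopy from $S'$ to $T_1$, we see that $S$ is isotopic to a level $T_0<T_1$. By Lemma \ref{lem:chain}, $W(T_1,S)$ is a product. So $S'$ is isotopic to $S$.

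Projecting gives a proper homotopy from $R'$ to $R$ in $X$. After an isotopy supported near $\partial X$, we may take it to be constant on the boundary. Incompressible surfaces which are homotopic in this way are isotopic \cite[Corollary 5.5]{Wa}. This proves (1).

For (2), apply (1) to $\psi(R)$ and $R'$, where $\psi$ is the symmetry, and recall that $\psi$ is isotopic to the identity of $S^3$.
\end{proof}

The example with $r=3a$ is given in Subsection \ref{sub:three}.

\section{Using the Floer type to distinguish Seifert surfaces}\label{sec:floer}

\subsection{The Seifert form}

For $y\in H_1(R)$, let $y^\pm$ be its two push-offs. The map $y\mapsto y^+-y^-$ is an isomorphism $H_1(R)\to H_1(S^3\setminus R)$, and up to sign it is the duality isomorphism used in \cite{HJS}. It carries the Seifert form $\operatorname{lk}(x,y^+)$ to a form on $H_1(S^3\setminus R)$, which we write as a dot product.

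\begin{defn}\label{def:type}
Two Seifert surfaces $R$ and $R'$ have the \emph{same Floer type} if there is an isomorphism $f\colon H_1(S^3\setminus R)\to H_1(S^3\setminus R')$ which preserves the Seifert form, together with an $f$-affine bijection of $\mathrm{Spin}^c$ structures under which $SFH(S^3(R))$ and $SFH(S^3(R'))$ are isomorphic as graded groups. We include the relative $\Z/2$ grading, which carries no information when $r=a$.
\end{defn}

Equivalent surfaces have the same Floer type \cite{HJS}.

In the block $W(S,tS)$, the push-offs $y^+$ and $y^-$ represent the classes $y$ and $ty$ of $A$. Hence $H_1(S^3\setminus R)$ maps isomorphically onto
\begin{equation}\label{eq:lambda}
\Lambda_S=(1-t)H_1(S)\subset A.
\end{equation}
With a sign that depends only on conventions, $\operatorname{lk}(x,y^+-y^-)=\pm\omega(x,y)$. It follows that $\operatorname{lk}(x,y^+)=\pm\omega(x,(1-t)^{-1}y)$. So the Seifert forms on the various $\Lambda_S$ are all restrictions of one nondegenerate form on $A_\Q$.

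The identity $\operatorname{lk}(x,y^-)=\operatorname{lk}(y,x^+)$ becomes
\[
x\cdot ty=y\cdot x .
\]
Thus $t$ is an isometry, and since the form determines $t$, every isometry of $A_\Q$ commutes with $t$.

\subsection{The technique}

For levels $T<T'$, let $P(T,T')$ be the Newton polytope of the image of $\tau(W(T,T'))$ in the domain $\Z[A]$. This image is nonzero by (F4), and the polytope is defined up to translation. Torsion is multiplicative for a triple, so for $T<T'<T''$ we have the Minkowski sum
\begin{equation}\label{eq:mink}
P(T,T'')=P(T,T')+P(T',T'').
\end{equation}

Put $P_S=P(S,tS)$. Let $\mathcal E$ be the set of lines through the origin of $A_\Q$ which are parallel to an edge of some $t^nP_S$. It is a finite union of orbits of $t$.

\begin{lem}\label{lem:edges}
The set $\mathcal E$ is independent of the Seifert surface. It is nonempty if $a>1$.
\end{lem}

\begin{proof}
The edge directions of a Minkowski sum are exactly those of its summands. If $S'$ lifts another minimal genus Seifert surface, then $t^{-N}S<S'<tS'<t^NS$ for large $N$. By \eqref{eq:mink}, $P_{S'}$ is a summand of $\sum_{n=-N}^{N-1}t^nP_S$. So its edge directions lie in $\mathcal E$, and the first claim follows by symmetry.

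By (F4), $\tau(S^3(R))$ has at least $a$ terms. Since $H_1(S^3\setminus R)$ injects into $A$, the polytope $P_S$ is not a point when $a>1$.
\end{proof}

\begin{prop}\label{prop:unit}
Suppose that $\Delta_K$ is irreducible and $a>1$. Let $f$ be an isometry of $A_\Q$ which carries $P_S$ to a translate of $P_{S'}$. Then $f$ is multiplication by an element of $U$.
\end{prop}

\begin{proof}
The space $A_\Q$ is one-dimensional over $\Q(\theta)$, with $t$ acting as $\theta$. As $f$ commutes with $t$, it is multiplication by some $u$. The adjoint of $t$ is $t^{-1}$, so the adjoint of $u$ is $\bar u$, and $u\bar u=1$.

By Lemma \ref{lem:edges}, $f$ permutes the finitely many orbits of $t$ in the nonempty set $\mathcal E$. So $u^m\ell=\theta^j\ell$ for some line $\ell$ and some $m\geq1$. Then $c=u^m\theta^{-j}$ is rational and $c\bar c=1$. Hence $u^{2m}=\theta^{2j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
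The group $U$ consists of units of the ring of integers of $\Q(\theta)$ with $a$ inverted, so it is finitely generated. As $U/\theta^\Z$ is torsion, $\iota(K)$ is finite.

If $a=1$, then $r=1$, so $K$ is fibered and there is only one surface. Suppose that $a>1$ and that $R'$ has the same Floer type as $R$. The isomorphism $f$ of Definition \ref{def:type} extends to an isometry of $A_\Q$ which carries $\Lambda_S$ to $\Lambda_{S'}$, and $P_S$ to a translate of $P_{S'}$. By Proposition \ref{prop:unit}, $\Lambda_{S'}=u\Lambda_S$ for some $u\in U$. By Theorem \ref{thm:main}(1), the strong equivalence class of $R'$ is determined by the coset of $u$ modulo $\pm\theta^\Z$. This gives the bound. The last assertion follows, since strong equivalence implies equivalence, which implies equality of Floer types.
\end{proof}

To compute $\iota$, let $d(u)$ be the norm of the denominator ideal of $u$. Then $d(u^m)=d(u)^m$ for $m\geq1$, and $d(\theta^{\pm1})=a$ by Gauss's lemma. If $u^m=\theta^j$ and $a$ is not a perfect power, it follows that $m$ divides $j$. Then $u\theta^{-j/m}$ is a root of unity. This proves the criterion in the introduction.

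\begin{ex}\label{ex:83}
The knot $8_3$ has $\Delta_K\doteq4t^2-9t+4$ and $\Q(\theta)=\Q(\sqrt{17})$, so $U/\pm1$ is infinite cyclic. If $\iota>1$, then $\pm\theta=u^p$ for some $u\in U$ and some prime $p$. Since $d(u)^p=4$, we have $p=2$. Then $(u+\bar u)^2=2\pm\frac94$, which is not the square of a rational number. So $\iota=1$. The two surfaces of $8_3$ are not strongly equivalent \cite{HT}, and hence they have different Floer types and are inequivalent. This is the main theorem of \cite{HJS}.
\end{ex}

\subsection{Plumbings}

Our remaining examples are plumbings, and we first record how their invariants behave. The construction in the next lemma is standard; see \cite{Ko,Sa}.

Let $R$ be a plumbing of surfaces $R_1\subset B_1$ and $R_2\subset B_2$ along a square $D$ in the sphere $\partial B_1=\partial B_2$. Number the balls so that the positive normal of $D$ points into $B_1$. Replacing $D$ by the complementary disk $D'$ in this sphere gives the \emph{dual} plumbing $R'$, which has the same boundary. Write $H_1(S^3\setminus R)=G_1\oplus G_2$, where $G_i\cong H_1(S^3\setminus R_i)$ is carried by $B_i$.

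\begin{lem}\label{lem:dual}
The surface $R'$ is isotopic to a surface which splits $S^3(R)$ into a lower part $W_1$ and an upper part $W_2$. Here $W_i$ is $S^3(R_i)$ with a product attached along product disks. In particular
\[
\tau(S^3(R))=\tau(S^3(R_1))\,\tau(S^3(R_2)).
\]
If $R$ is a minimal genus Seifert surface for $K$ with lift $S$, then $R'$ has a lift $S'$ with $W(S,S')=W_1$ and $\Lambda_{S'}=tG_1\oplus G_2$.
\end{lem}

\begin{proof}
Let $F_i$ be the closure of $R_i\setminus D$, and let $N_i$ be $B_i$ cut along $F_i$. Then $N_i$ is a copy of $S^3(R_i)$, and $S^3(R)=N_1\cup_{D'}N_2$. Form the union of $D'$, the copy of $F_1$ in the top of $S^3(R)$, and the copy of $F_2$ in the bottom. Pushed into the interior, this copy of $R'$ splits $S^3(R)$ into $W_1=N_1\cup(F_2\times I)$ and $W_2=N_2\cup(F_1\times I)$. The product pieces do not affect the torsion. Finally, the block between $S'$ and $tS'$ is $W_2\cup tW_1$.
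\end{proof}

Now let $\Gamma$ be a planar tree with a perfect matching and with nonzero integer weights $w_v$. Plumb unknotted annuli with $w_v$ full twists according to $\Gamma$. The boundary is a knot $K$ with $a=\prod|w_v|$, and the surface has minimal genus. The plumbing spheres are disjoint, and in each of them we may use either disk. This gives one Seifert surface for $K$ for each orientation of the edges of $\Gamma$.

In the basis of core curves, the Seifert matrix has diagonal entries $w_v$. For each edge, one of the two corresponding off-diagonal entries is $\pm1$, and the orientation of the edge says which. All other entries vanish. Since $\Gamma$ is a tree, the signs can be removed by changing the signs of basis vectors.

The meridians $c_v$ of the annuli form the basis of the homology of the complement which is dual to the cores. By Lemma \ref{lem:dual},
\begin{equation}\label{eq:box}
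\tau=\prod_v\big(1+c_v+\dots+c_v^{|w_v|-1}\big).
\end{equation}
So if $K$ is alternating, (F5) shows that the Floer type is determined by the Seifert form together with the coordinate functionals, up to sign, at the vertices with $|w_v|>1$.

Fix one of these surfaces and a lift of it, and regard the $c_v$ as elements of $A$. Each edge divides $\Gamma$ into two sides, one of which plays the role of $R_1$. Call $h\colon\operatorname{Vert}(\Gamma)\to\Z$ a \emph{height function} if $h_v-h_{v'}\in\{0,1\}$ for each edge $vv'$, where $v$ is the endpoint on that side.

By Lemma \ref{lem:dual}, reversing an edge of the fixed surface raises the heights on that side by one. Its effect on $A_S$ has index $\prod|w_v|$, the product being taken over that side. Hence the lifts $S_h$ of our surfaces are indexed by the height functions, and
\begin{equation}\label{eq:heights}
A_{S_h}=\sum_v\sum_{n<h_v}\Z\,t^nc_v,\qquad
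[A_{S_{h'}}:A_{S_h}]=\prod_v|w_v|^{h'_v-h_v}\quad\text{if }h\leq h'.
\end{equation}

\subsection{Calculations}

\subsubsection{The constant three}\label{sub:three}

Let $R_1$ be the standard genus one surface of the pretzel knot $P(-3,5,5)$. Its Seifert matrix has determinant $-1$, and $\HFK(\partial R_1,1)$ has rank $3$ \cite[Theorem 1.3]{OS2}. Let $R_2$ be the plumbing of two annuli with weights $2$ and $-2$. Plumb the first of these annuli to $R_1$, along a cocore of a band with five half twists, to obtain $R$.

The knot $K=\partial R$ has genus two and $a=4$. By the Murasugi sum formula \cite{Ni}, $r=12$. It is a Montesinos knot with three rational tangles, of denominators $3$, $5$ and $85\pm4$. It is not fibered, so it is not a torus knot, and therefore it is hyperbolic \cite{Oe}.

Let $R'$ be the dual plumbing, and let $S<S'$ be as in Lemma \ref{lem:dual}. The region $W(S,S')$ has $\rho(S,S')=3$, so it is not a product. It is an integral homology product, however, so $H_1(S)$ and $H_1(S')$ have the same image in $A$. Thus $\Lambda_S=\Lambda_{S'}$ by \eqref{eq:lambda}, and $A_S=A_{S'}$.

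Suppose that a symmetry carries $R$ to $R'$. Choose a lift $\psi$ with $\psi S=S'$, so that $S<\psi S<\psi^2S<\cdots$. As $K$ is hyperbolic, its symmetry group is finite, and $\psi^mS$ is isotopic to $t^jS$ for some $m\geq1$ and some $j$. Since $\psi$ preserves $A_S$ and $a>1$, we must have $j=0$. Now Lemma \ref{lem:chain} says that $W(S,S')$ is a product, a contradiction. So $R$ and $R'$ are inequivalent although their lattices agree. This completes the proof of Theorem \ref{thm:main}.\qed

\subsubsection{The two-bridge knot}

Let $\Gamma$ be the path with weights
\[
(1,-1,2,1,-1,2,1,-1).
\]
The continued fraction $2-1/(-2-1/(4-\cdots))$ formed from the doubled weights is $1995/818$, and $K$ is the corresponding two-bridge knot. Let $R$ be the surface with all edges directed forwards, and $R'$ the one with all edges directed backwards.

\smallskip
\emph{The surfaces are inequivalent.} We have $818^2\equiv799\not\equiv1\pmod{1995}$. So $K$ is hyperbolic, and its group of orientation-preserving isometries is $\Z/2\times\Z/2$ \cite[Proposition 4.1]{ALSS}. The nontrivial elements are two strong inversions and a rotation whose axis misses $K$ \cite[Section 2.4]{RW}. The rotation has a fixed point in $X$, so it lifts to an involution of $\X$. Therefore any lift of a symmetry induces a map $f$ on $A$ with $f^2=t^{2n}$ for some $n$.

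Reversing all seven edges raises the heights at the two vertices of weight $2$ by $5$ and by $2$. By \eqref{eq:heights}, there are lifts with $A_S\subset A_{S'}$ of index $2^7$. If $A_{S'}=fA_S$, then $A_S$ has index $2^{14}$ in $f^2A_S=t^{2n}A_S$. But that index is $4^{2n}$, a contradiction.

\smallskip
\emph{The Floer types agree.} The Seifert matrix of $R$ has the listed weights on its diagonal, ones just above the diagonal, and zeros elsewhere. If we number the vertices backwards, the Seifert matrix of $R'$ has the same shape, with diagonal $(-1,1,2,-1,1,2,-1,1)$. By \eqref{eq:box}, it suffices to find a congruence between these matrices which preserves the third and sixth coordinates.

Let $\mathcal O=\Z[\varphi]$, where $\varphi^2=\varphi+1$. Give it the conjugation $\bar\varphi=1-\varphi=-\varphi^{-1}$ and the functional $\lambda(m+n\varphi)=m$. On $\mathcal O^3$, with standard basis $\varepsilon_1,\varepsilon_2,\varepsilon_3$, put $\langle p,q\rangle=\sum\bar p_iq_i$. Consider the two triples
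\begin{align*}
\alpha&=(-\varphi,\varphi^{-2},0),&\beta&=(0,-\varphi,\varphi^{-2}),&\gamma&=(-\varphi^3,1,-\varphi^{-3}),\\
\alpha'&=(-1,-\varphi^{-3},0),&\beta'&=(0,-1,-\varphi^{-3}),&\gamma'&=(\varphi^3,1,\varphi^{-3}).
\end{align*}
They have the same Gram matrix: $\langle\alpha,\beta\rangle=-\varphi^3$ and $\langle\gamma,\gamma\rangle=-1$, while $\langle\alpha,\alpha\rangle$, $\langle\beta,\beta\rangle$, $\langle\alpha,\gamma\rangle$ and $\langle\beta,\gamma\rangle$ vanish. Its determinant is a unit, so both triples are bases of $\mathcal O^3$. Hence some isometry $\Phi$ of $\mathcal O^3$ sends $\alpha$ to $\alpha'$ and $\beta$ to $\beta'$.

Define an integral form on $\mathcal O^3\oplus\Z x\oplus\Z y$ by
\[
B(p+mx+ny,\ q+m'x+n'y)=\lambda\langle p+m\alpha+n\beta,\,q\rangle+2mm'+2nn'-mn',
\]
and define $B'$ in the same way using $\alpha'$ and $\beta'$. Then $\Phi\oplus\mathrm{id}$ is an isometry from $B$ to $B'$ which preserves the coefficients of $x$ and $y$.

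The values of $\lambda$ on $\varphi^{-1},1,\varphi,\varphi^2,\varphi^3$ are $-1,1,0,1,1$. Using them, one finds that the matrix of $B$ in the basis
\[
\varepsilon_1,\ \bar\varphi\varepsilon_1,\ x+\varphi\varepsilon_1,\ \varepsilon_2,\ \bar\varphi\varepsilon_2,\ y+\varphi\varepsilon_2,\ \varepsilon_3,\ \bar\varphi\varepsilon_3
\]
is the Seifert matrix of $R$. Likewise, the matrix of $B'$ in the basis
\[
\varphi^{-1}\varepsilon_1,\ \varphi^{-2}\varepsilon_1,\ x+\varepsilon_1,\ \varphi^{-1}\varepsilon_2,\ \varphi^{-2}\varepsilon_2,\ y+\varepsilon_2,\ \varphi^{-1}\varepsilon_3,\ \varphi^{-2}\varepsilon_3
\]
is the Seifert matrix of $R'$. In both bases the third and sixth coordinates are the coefficients of $x$ and $y$. This proves Theorem \ref{thm:fail}(1).\qed

\subsubsection{Many surfaces of one Floer type}

Let $\Gamma$ have a central vertex of weight $-2$ and $g$ legs. One leg is a single vertex of weight $2$. Each of the other $g-1$ legs has two vertices, with weights $2$ and $-2$ reading outwards. The weights alternate in sign, and $K$ is a prime alternating Montesinos knot of genus $g$. One of its rational tangles has denominator $4$, and the other $g-1$ have denominator $17$.

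The $2^{2g-1}$ plumbed surfaces are pairwise strongly inequivalent. This is due to Sakuma \cite{Sa}, and it also follows from \eqref{eq:heights}. Indeed, $h''=\max(h,h')$ is a height function with $A_{S_{h''}}=A_{S_h}+A_{S_{h'}}$. So if $A_{S_h}=A_{S_{h'}}$, the index formula gives $h=h''=h'$.

For a Montesinos knot with at least four tangles, the mapping class group of $(S^3,K)$, with the orientation of $S^3$ preserved, is an extension by $\Z/2$ of the group of dihedral permutations of the tangles which preserve their fractions modulo $1$ \cite{BZ}. Such a permutation fixes the tangle of denominator $4$, so in our case the mapping class group has order at most $4$. Thus an equivalence class contains at most four strong equivalence classes.

By \eqref{eq:box}, the Floer type depends only on the abstract weighted oriented tree, and not on the cyclic order of the legs. The short leg has two orientations and each long leg has four. So at most $2\binom{g+2}{3}$ Floer types occur among our surfaces. One of them is shared by at least
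\[
\frac{2^{2g-1}}{4\cdot2\binom{g+2}{3}}\geq\frac{4^g}{5g^3}
\]
equivalence classes, where the inequality uses $g\geq4$. This proves Theorem \ref{thm:fail}(2).\qed

\subsection{A consequence for connected sums}

\begin{cor}\label{cor:sum}
Let $K_1,\dots,K_n$ be non-fibered alternating knots with irreducible Alexander polynomials and $\iota(K_i)=1$. Suppose that $K_i=K_j$ as oriented knots whenever $\Delta_{K_i}=\Delta_{K_j}$. Then two minimal genus Seifert surfaces for $K_1\#\cdots\#K_n$ are equivalent if and only if they have the same Floer type. In particular, the sum of $n$ copies of $8_3$ has exactly $n+1$ equivalence classes.
\end{cor}

\begin{proof}
A minimal genus Seifert surface can be isotoped to meet each decomposing sphere in one arc. So the two surfaces are boundary connected sums of minimal genus surfaces $R_i$ and $R_i'$ for the $K_i$. The module $A_\Q$ is the orthogonal sum of the simple modules $A_i$ of the summands, and the lattices and polytopes split accordingly.

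An isomorphism $f$ of Floer types commutes with $t$ and takes edges of one polytope to edges of the other. Each edge is parallel to one of the $A_i$, and each $A_i$ is parallel to some edge, since $K_i$ has $a>1$. Hence $f(A_i)=A_{\sigma(i)}$ for a permutation $\sigma$, and so $K_i=K_{\sigma(i)}$. The restriction of $f$ matches the lattice and polytope of $R_i$ with those of $R'_{\sigma(i)}$. By Proposition \ref{prop:unit} and Theorem \ref{thm:main}, $R_i$ is equivalent to $R'_{\sigma(i)}$. As boundary connected sum is commutative, the two surfaces are equivalent.

The argument also shows that the equivalence class of the sum determines the unordered collection of the classes of the $R_i$. The knot $8_3$ has exactly two classes, by \cite{HT} and Example \ref{ex:83}, which gives the count.
\end{proof}

\section{Questions for further research}

Theorem \ref{thm:main} decides when two given surfaces are the same, but it does not list the lattices which occur. For an alternating knot one would like to read this list from a diagram. It would be interesting to know whether an alternating knot of genus $g$ can have more than the $2^{2g-1}$ equivalence classes found by Roberts.

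The bound $r<3a$ cannot be relaxed, but we have not settled the role of the hypothesis on $\Z^2$. Twisting along a torus of winding number zero preserves the lattice, and it can change the strong equivalence class \cite{B3}. It does not change the equivalence class, however, so part (2) of Theorem \ref{thm:main} may hold for every knot with $r<3a$.

Finally, the surfaces in Theorem \ref{thm:fail}(2) arise from permuting the branches of a tree, which suggests mutation, while the proof of Theorem \ref{thm:fail}(1) is arithmetic. Is there a geometric operation which accounts for all coincidences of Floer type among the surfaces of an alternating knot?

\begin{thebibliography}{99}
\bibitem{AZ} I. Agol and Y. Zhang, \emph{Guts in sutured decompositions and the Thurston norm}, arXiv:2203.12095.
\bibitem{ALSS} S. Aimi, D. Lee, S. Sakai and M. Sakuma, \emph{Classification of parabolic generating pairs of Kleinian groups with two parabolic generators}, arXiv:2001.11662.
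\bibitem{Al} I. Altman, \emph{Sutured Floer homology distinguishes between Seifert surfaces}, arXiv:1012.5904.
\bibitem{B1} J. Banks, \emph{Minimal genus Seifert surfaces for alternating links}, New York J. Math. 28 (2022).
\bibitem{B2} J. Banks, \emph{Knots with many minimal genus Seifert surfaces}, arXiv:1308.3218.
\bibitem{B3} J. Banks, \emph{On links with locally infinite Kakimizu complexes}, Algebr. Geom. Topol. 11 (2011).
\bibitem{BZ} M. Boileau and B. Zimmermann, \emph{Symmetries of nonelliptic Montesinos links}, Math. Ann. 277 (1987).
\bibitem{FJR} S. Friedl, A. Juh\'asz and J. Rasmussen, \emph{The decategorification of sutured Floer homology}, J. Topol. 4 (2011).
\bibitem{Ha} R. Hartley, \emph{Knots with free period}, Canad. J. Math. 33 (1981).
\bibitem{HT} A. Hatcher and W. Thurston, \emph{Incompressible surfaces in 2-bridge knot complements}, Invent. Math. 79 (1985).
\bibitem{HJS} M. Hedden, A. Juh\'asz and S. Sarkar, \emph{On sutured Floer homology and the equivalence of Seifert surfaces}, arXiv:0811.0178.
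\bibitem{HS} M. Hirasawa and M. Sakuma, \emph{Minimal genus Seifert surfaces for alternating links}, KNOTS '96 (Tokyo), 1997.
\bibitem{J1} A. Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006).
\bibitem{J2} A. Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. 12 (2008).
\bibitem{J3} A. Juh\'asz, \emph{Knot Floer homology and Seifert surfaces}, Algebr. Geom. Topol. 8 (2008).
\bibitem{Ka} O. Kakimizu, \emph{Finding disjoint incompressible spanning surfaces for a link}, Hiroshima Math. J. 22 (1992).
\bibitem{Ko} T. Kobayashi, \emph{Uniqueness of minimal genus Seifert surfaces for links}, Topology Appl. 33 (1989).
\bibitem{LY} W. Liu and H. Yuan, \emph{S-equivalent Seifert forms with no common knot}, arXiv:2612.01615.
\bibitem{MO} C. Manolescu and P. Ozsv\'ath, \emph{On the Khovanov and knot Floer homologies of quasi-alternating links}, Proceedings of the G\"okova Geometry-Topology Conference 2007.
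\bibitem{Me} W. Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984).
\bibitem{Ni} Y. Ni, \emph{Sutured Heegaard diagrams for knots}, Algebr. Geom. Topol. 6 (2006).
\bibitem{Oe} U. Oertel, \emph{Closed incompressible surfaces in complements of star links}, Pacific J. Math. 111 (1984).
\bibitem{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and alternating knots}, Geom. Topol. 7 (2003).
\bibitem{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology, genus bounds, and mutation}, Topology Appl. 141 (2004).
\bibitem{PS} P. Przytycki and J. Schultens, \emph{Contractibility of the Kakimizu complex and symmetric Seifert surfaces}, arXiv:1004.4168.
\bibitem{RW} A. Reid and G. Walsh, \emph{Commensurability classes of 2-bridge knot complements}, arXiv:math/0612473.
\bibitem{Ro} L. Roberts, arXiv:1308.2899.
\bibitem{Sa} M. Sakuma, \emph{Minimal genus Seifert surfaces for special arborescent links}, Osaka J. Math. 31 (1994).
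\bibitem{Tr} H. Trotter, \emph{On S-equivalence of Seifert matrices}, Invent. Math. 20 (1973).
\bibitem{Va} F. Vafaee, \emph{Seifert surfaces distinguished by sutured Floer homology but not its Euler characteristic}, arXiv:1204.2452.
\bibitem{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).
\end{thebibliography}

\end{document}
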